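\documentclass{amsart}
\usepackage{amssymb,mathtools}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{df}{Definition}
\newtheorem{rem}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\perm}{\mathfrak{S}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\dist}{\operatorname{dist}}

\title[Series of singularities]{Series of singularities, discriminant complements and iterated loop spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

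\begin{abstract}
Let $U(f)$ be the complement of the discriminant in the base of a versal unfolding of an isolated hypersurface singularity $f$. For $f=x^n$ this is a classifying space of the braid group.
We prove that, for every $f$, the integral homology group $H_i(U(f))$ depends only on the $(2i-1)$-jet of $f$. The bound is sharp. Homological stability along every series of singularities follows. We also prove it for the universal Milnor fibre, for the associated cyclic covers, and for coefficients in tensor powers of their homology.

For the series $g(y)+x^n$ we identify the stable homology with the homology of an explicit double loop space. For the superelliptic singularities $y^d+x^n$ it agrees with the stable homology of the braid groups at all primes greater than $d/2$, and integrally for $d=3$. For $y_1^3+y_2^3+x^n$ the stable rational homology grows exponentially.
\end{abstract}

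\maketitle

\section{Introduction}
Let $f:(\C^m,0)\to(\C,0)$ be a holomorphic germ with an isolated critical point, let $(f_\lambda)$ be a versal unfolding of $f$, and let
$$
U(f):=\{\lambda \mbox{ small}\mid \mbox{the hypersurface } f_\lambda=0 \mbox{ is smooth in the Milnor ball}\}.
$$
If $f$ is simple, $U(f)$ is a classifying space for the Artin group of the same type (\cite{bri}, \cite{del}). Along the series $A_n$ and $D_n$ the homology of these spaces stabilizes (\cite{arn}, \cite{bri}, \cite{gor}).

Callegaro and Salvetti \cite{cs} proved stability for the family $E^d_n$ of superelliptic curves $y^d=(x-x_1)\cdots(x-x_n)$, which they identified as a classifying space for the complex braid group $B(d,d,n)$. The stable integral homology was recently determined by Bianchi, Callegaro, Caputi and Salvatore \cite{bccs}. For $d=2$ these curves give all the smoothings of the singularity $y^d=x^n$. For $d\geq3$ they give only a small part of them. Already for $d=3$ the full families run through $D_4$, $E_6$, $E_8$ and then leave the range of finite reflection groups.

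For arbitrary singularities, Vassiliev (\cite{vas88}, \cite{vas}) computed the limit of the cohomology of $U(f)$ over all adjacencies in $m$ variables: it is the cohomology of $\Omega^{2m}S^{2m+1}$. In this limit the multiplicity tends to infinity. Along a series the low order jets are fixed, and the example of $D_n$ shows that they remain visible in homology.

We show that a fixed homology group sees nothing but a finite jet. Write $\mm$ for the maximal ideal of the ring of germs.

\begin{thm}[see Theorem \ref{thm:det}]\label{thm:A}
Let $f$, $f'$ be isolated hypersurface singularities with $f-f'\in\mm^N$. Then
$$
H_i(U(f);\Z)\simeq H_i(U(f');\Z)\qquad\mbox{for } i\leq N/2.
$$
\end{thm}

The range depends neither on the Milnor number nor on the number of variables, and $f$, $f'$ need not have the same topological type. For $m=1$ it is Arnold's range for the braid groups, which is sharp (Remark \ref{rem:sharp}). If $f_\infty$ has a one-dimensional critical locus and $\ell$ is a generic linear form, then $f_\infty+\ell^n$ is an isolated singularity for large $n$ (\cite{iom}). Theorem \ref{thm:A} gives homological stability for each of these series.

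Over $U(f)$ we have the bundle of Milnor fibres $\Sigma^0=\{f_\lambda=0\}$ and, for $d\geq2$, the bundle of cyclic covers $\Sigma^d=\{w^d=f_\lambda\}$. Let $\nu\geq1$ be the complex dimension of $\Sigma^d$. We write $E^{d,r}(f)$ for the $r$-th fibre power of the bundle and $\cH_d(f)$ for the local system $H_\nu(\Sigma^d;\Z)$.

\begin{thm}[see Theorems \ref{thm:det}, \ref{thm:twisted}]\label{thm:B}
Let $f$, $f'$ and $N$ be as above.
\begin{enumerate}[wide=0pt]
\item The groups $H_i(E^{d,r}(f))$ and $H_i(E^{d,r}(f'))$ are isomorphic for $2i+r\leq N$.
\item The groups $H_i(U(f);\cH_d(f)^{\otimes r})$ and $H_i(U(f');\cH_d(f')^{\otimes r})$ are isomorphic for $2i+(2\nu+1)r\leq N$. Over $\Q$ the same holds for every Schur functor of degree $r$, in particular for symmetric powers.
\end{enumerate}
\end{thm}

Since $E^{d,1}(x^n)\simeq E^d_n$, the first part recovers the stable range $i<n/2$ found in \cite{cs} for $B(d,d,n)$.

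Next we identify the stable groups. Let $g(y)$ be an isolated singularity with versal unfolding $(g_\lambda)$. Let $Y_s(g)$ be the space of tuples $(\lambda;\xi_1,\dots,\xi_s)$, with $\lambda$ small and $\xi_a$ tangent vectors at $\lambda$, such that the functions
$$
g_\lambda,\quad d_yg_\lambda,\quad \partial_{\xi_1}g_\lambda,\ \dots,\ \partial_{\xi_s}g_\lambda
$$
have no common zero in the Milnor ball.

\begin{thm}[see Theorem \ref{thm:loop}]\label{thm:C}
Let $h(x_1,\dots,x_s)\in\mm^N$ be an isolated singularity. Then
$$
H_i(U(g(y)+h(x)))\simeq H_i(\Omega^{2s}Y_s(g))\qquad\mbox{for } i\leq N/2.
$$
In particular the stable homology of the series $g(y)+x^n$ is that of $\Omega^2Y_1(g)$.
\end{thm}

For $g=y^2$ one has $Y_s(g)\simeq S^{2s+1}$, and the statement reduces to the theorems of Segal \cite{seg} (for $s=1$) and of Vassiliev. We work out the following consequences.

\begin{thm}[see Theorems \ref{thm:super}, \ref{thm:H2}, \ref{thm:exp}]
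\begin{enumerate}[wide=0pt]
\item[]
\item For $i\leq n/2$ and every prime $\ell>d/2$ we have
$$H_i(U(y^d+x^n);\Z_{(\ell)})\simeq H_i(\Br_n;\Z_{(\ell)}).$$
For $d=3$ this holds with integer coefficients.
\item The group $H_2(U(f))$ is trivial for $A_1$ and $A_2$, is $(\Z/2)^3$ for $D_4$, is $(\Z/2)^2$ for $D_n$ with $n\geq5$, and is $\Z/2$ for every other isolated hypersurface singularity.
\item The stable rational homology of the series $y_1^3+y_2^3+x^n$ is the rational homology of $\Omega^2(S^3\vee S^9\vee S^{10})$.
\end{enumerate}
\end{thm}

The resolution of the discriminant that we use is Vassiliev's \cite{vas}. Its truncation, and the approximation of continuous maps by polynomials in $x$ and $\bar x$, are due to Mostovoy (\cite{mos06}, \cite{mos12}). The closest recent work is Aumonier's h-principle \cite{aum} for sections of jet ample bundles on projective varieties, and its version with marked points by Aumonier and Das \cite{ad}. Theorem \ref{thm:C} is a local counterpart of that h-principle. It is also a topological analogue of the semiample Bertini theorem of Erman and Wood \cite{ew}.

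In the global results singular points can be prescribed freely. This fails for a small perturbation of a fixed germ: the configurations of $k$ singular points that occur form a space $W_k(f)$ which depends on $f$. We prove two things about it. First, $W_k(f)$ is the trace of a regular neighbourhood of a compact set of limiting linear systems, and this compact set depends only on $f$ modulo $\mm^{2k}$ (Section \ref{sec:det}). Second, for $f=g(y)+h(x)$ the constraints between points with different $x$-coordinates can be dropped without changing homology (Section \ref{sec:clusters}).

Our statements concern the spaces $U(f)$. We do not claim that these are aspherical, and we do not compute the stable twisted groups. For the braid groups, stability with tensor power coefficients is already a case of \cite{rww}, and in the hyperelliptic case much more is known rationally (\cite{bdpw}, \cite{mpprw}).

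\setcounter{tocdepth}{1}
\tableofcontents

\section{General setting}\label{sec:setting}

Homology has integer coefficients unless others are indicated. We write $\Conf_k(X)$ for the space of unordered configurations of $k$ points in $X$, and $\pm\Z$ for the sign local system on it or on any space mapping to it. A \emph{singularity} is a germ $f\in\mm^2$ with an isolated critical point, and $\mu(f)$ is its Milnor number. A \emph{singular zero} of a function $p$ is a point where $p$ and $dp$ vanish.

Let $\Pol$ be the space of polynomials on $\C^m$ of degree at most $D$ in each variable, with the Hermitian norm for which the monomials are orthonormal. Taking products of affine linear forms one sees that:
\begin{equation}\label{eq:interp}
\parbox{0.85\textwidth}{if $2k+l\leq D$, then the $1$-jets of an element of $\Pol$ at $k$ distinct points, and its values at $l$ further distinct points, can be prescribed arbitrarily.}
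\end{equation}
For a finite set $P\subset\C^m$, let $V_P\subset\Pol$ be the subspace of polynomials with a singular zero at each point of $P$.

A singularity is right equivalent to each of its Taylor polynomials of high order. We therefore assume that $f\in\Pol$ and $D\geq\mu(f)$. Then $\Pol$ spans the Jacobian algebra, so it is the base of a versal unfolding of $f$ for right equivalence. Let $B_\epsilon\subset\C^m$ be the open ball of radius $\epsilon$ about $0$, and let $M(f,\delta)\subset\Pol$ be the open ball of radius $\delta$ about $f$. We write $0<\delta\ll\epsilon\ll1$ to mean that $\epsilon$ is small enough and that $\delta$ is small enough in terms of $\epsilon$.

\begin{df}
For $0<\delta\ll\epsilon\ll1$ we set
$$
U(f):=\{p\in M(f,\delta)\mid p \mbox{ has no singular zero in } B_\epsilon\}.
$$
For $p\in M(f,\delta)$ and $d\geq2$ we set
$$
\Sigma^d_p:=\{(z,w)\in B_\epsilon\times\C\mid w^d=p(z)\},\qquad
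\Sigma^0_p:=\{(z,0)\in B_\epsilon\times\C\mid p(z)=0\}.
$$
For $r\geq0$, the space $E^{d,r}(f)$ consists of a polynomial $p\in U(f)$ together with an ordered $r$-tuple of points of $\Sigma^d_p$.
\end{df}

Thus $E^{d,0}(f)=U(f)$. We put $\nu=m$ for $d\geq2$ and $\nu=m-1$ for $d=0$, and we use $d=0$ only when $m\geq2$.

The following facts are standard (see \cite{agv}, \cite{loo}). A versal unfolding is induced from the miniversal one by a submersion. The homotopy type of $E^{d,r}(f)$, with its action of $\perm_r$, depends only on the right equivalence class of $f$, and any versal unfolding may be used to define it. The map $E^{d,1}(f)\to U(f)$ is a fibre bundle. Its fibre is the Milnor fibre of $f$ or of $f-w^d$, and has the homotopy type of a wedge of $\nu$-spheres.

\begin{rem}\label{rem:section}
The boundaries of the fibres $\Sigma^d_p$ are non-empty and form a bundle over the whole ball $M(f,\delta)$. Hence $E^{d,1}(f)\to U(f)$ has a section. The homology of the fibre power therefore splits into the relative homology of the fibrewise smash powers. For each of these the Serre spectral sequence has a single row, so
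\begin{equation}\label{eq:split}
H_j(E^{d,r}(f))\simeq\bigoplus_{S\subset\{1,\dots,r\}}H_{j-\nu|S|}(U(f);\cH_d(f)^{\otimes S}).
\end{equation}
The decomposition is $\perm_r$-equivariant, with the Koszul sign rule on the right.
\end{rem}

We shall use Hardt's theorem \cite[Thm.~9.3.2]{bcr}. It says that the target of a continuous semialgebraic map has a finite semialgebraic partition over each piece of which the map is a product projection, compatibly with finitely many given semialgebraic subsets of the source. The next two lemmas are forms of the uniqueness of semialgebraic neighbourhoods (compare \cite{dur}).

\begin{lem}\label{lem:monotone}
Let $A(\delta)$, $\delta>0$, be a semialgebraic family of sets, increasing with $\delta$. Then $A(\delta_1)\subset A(\delta_2)$ is a homotopy equivalence for all sufficiently small $\delta_1<\delta_2$.
\end{lem}
\begin{proof}
Let $\mathcal A=\{(\delta,a)\mid 0<\delta\leq\delta_2,\ a\in A(\delta)\}$. By Hardt's theorem, for small $\delta_2$ the inclusion of the fibre $A(\delta_1)$ in $\mathcal A$ is a homotopy equivalence. Increasing $\delta$ gives a deformation retraction of $\mathcal A$ onto $A(\delta_2)$. The composite is the given inclusion.
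\end{proof}

\begin{lem}\label{lem:box}
Let $\overline T$ be a locally compact semialgebraic set and $T\subset\overline T$ an open semialgebraic subset. Let $L$ be a local system on $T$, and $L_!$ its extension by zero. Let $(\rho_1,\rho_2):\overline T\to[0,\infty)^2$ be continuous, semialgebraic and proper, with zero set $F$. Put $W(\epsilon,\delta)=T\cap\{\rho_1<\epsilon,\ \rho_2<\delta\}$. For $0<\delta\ll\epsilon\ll1$ the natural map
$$
H^*_F(\overline T;L_!)\to H^*_c(W(\epsilon,\delta);L)
$$
is an isomorphism.
\end{lem}
\begin{proof}
Apply Hardt's theorem to the map $(\epsilon,t)\mapsto(\epsilon,\rho_2(t))$ on $\{(\epsilon,t)\mid t\in T,\ \rho_1(t)<\epsilon\}$. One piece of the partition contains a region $\{0<\epsilon<\epsilon_0,\ 0<\delta\leq\epsilon^a\}$ with $a$ a positive integer. For $\delta<\epsilon^a$ the set $W(\epsilon,\epsilon^a)\setminus W(\epsilon,\delta)$ is then a product with a half-open interval, so its compactly supported cohomology vanishes. We may therefore take $\delta=\epsilon^a$.

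The function $\rho=\max(\rho_1,\rho_2^{1/a})$ is proper and semialgebraic. The pair $(\overline T,T)$ is a product over some interval $(0,\epsilon_1)$, so $R\rho_*L_!$ is locally constant there. Hence, for $\epsilon<\epsilon_1$, its cohomology with support in $\{0\}$ equals its compactly supported cohomology on $[0,\epsilon)$.
\end{proof}

\section{Resolutions and spectral sequences}\label{sec:res}

This section gives Vassiliev's resolution in the form that we need.

Let $X$ be a locally compact semialgebraic set, and let $Z\subset X\times\C^m$ be a closed semialgebraic subset which is proper over $X$. We write $Z(x)$ for its fibres, which may be infinite. Put
$$
U=\{x\in X\mid Z(x)=\emptyset\},\qquad Z_k=\{(x,P)\in X\times\Conf_k(\C^m)\mid P\subset Z(x)\}.
$$

\begin{df}
For $K\geq0$, let $R_K$ be the set of pairs $(x,\theta)$, where $x\in X$ and $\theta$ is a non-negative measure, possibly zero, supported on at most $K$ points of $Z(x)$.
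\end{df}

Such a measure is determined by its moments of order at most $2K$. These embed $R_K$ as a semialgebraic subset of the product of $X$ with a Euclidean space. Suppose that a sequence in $R_K$ converges in this product. Then the masses are bounded and, by properness, so are the atoms. Hence weights and atoms converge along a subsequence. It follows that $R_K$ is closed in the product. It also follows that $R_0\subset\dots\subset R_K$ is a filtration by closed subsets, and that $R_k\setminus R_{k-1}$ is a bundle over $Z_k$ with fibre $(0,\infty)^k$ and orientation system $\pm\Z$. We get a spectral sequence
\begin{equation}\label{eq:ss}
E_1^{k,q}=H^q_c(Z_k;\pm\Z)\ \Rightarrow\ H^{k+q}_c(R_K),\qquad 0\leq k\leq K.
\end{equation}
Let $\pi:R_K\to X$ be the projection. We identify $U$ with the open set $\pi^{-1}(U)$.

\begin{prop}\label{prop:res}
The map $H^q_c(U)\to H^q_c(R_K)$ is an isomorphism for
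$$q\geq\dim_\R Z_{K+1}+K+2.$$
If $Z_{K+1}$ is empty, it is an isomorphism for all $q$.
\end{prop}
\begin{proof}
Let $X_+$ be the image of $Z_{K+1}$ in $X$. If $x\notin U\cup X_+$, then $\pi^{-1}(x)=[0,\infty)^j$ with $j\geq1$, and this space has no compactly supported cohomology. A point of $\pi^{-1}(X_+)$ is obtained from a point $(x,P)\in Z_{K+1}$ by putting weights on $K$ of the points of $P$. Hence $\dim_\R\pi^{-1}(X_+)\leq\dim_\R Z_{K+1}+K$.

Choose a semialgebraic stratification of $X\setminus U$ for which $X_+$ is a union of strata. By the Leray spectral sequence, the preimage of a stratum outside $X_+$ has no compactly supported cohomology. So $H^q_c(R_K\setminus U)=0$ for $q>\dim_\R Z_{K+1}+K$, and for all $q$ if $X_+$ is empty. The long exact sequence of the open set $U\subset R_K$ gives the result.
\end{proof}

We say that $(X,Z)$ is \emph{linear of codimension} $c\geq1$ in the following situation.
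\begin{enumerate}[label=(\roman*),wide=0pt]
\item $X$ is open and convex in a complex affine space of dimension $n$.
\item $Z$ is cut out in $X\times\Omega$, with $\Omega\subset\C^m$ open, by $m+c$ equations which are complex affine on $X$ and polynomial in $(z,\bar z)$.
\item The equations at any $k\leq K$ distinct points of $\Omega$ have independent linear parts. Either the same holds for $k=K+1$, or $Z_{K+1}$ is empty.
\end{enumerate}
Then $Z_k$ is an open subset with convex fibres of an affine bundle over $\Conf_k(\Omega)$. It is an oriented manifold of real dimension $2n-2ck$. Its image $W_k\subset\Conf_k(\Omega)$ is open. A partition of unity gives a section of $Z_k\to W_k$, so this map is a homotopy equivalence. Poincar\'e duality now turns \eqref{eq:ss} and Proposition \ref{prop:res} into the following statement.

\begin{cor}\label{cor:ss}
If $(X,Z)$ is linear of codimension $c$, there is a spectral sequence whose first page, in filtration $k$ and total degree $i$, is
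$$
H_{i-(2c-1)k}(W_k;\pm\Z),\qquad 0\leq k\leq K.
$$
The differentials raise $k$ and lower $i$ by one. The abutment $H_c^{2n-i}(R_K)$ equals $H_i(U)$ for $i\leq K$, and for all $i$ if $Z_{K+1}$ is empty. \qed
\end{cor}

For example, take $X=M(f,\delta)$, let $Z$ be given by the singular zeros in $B_\epsilon$, and let $D\geq 2K+2$. Then $c=1$, $U=U(f)$, and $W_k$ is the space
$$
W_k(f,\delta)=\{P\in\Conf_k(B_\epsilon)\mid\dist(f,V_P)<\delta\}.
$$

\begin{lem}\label{lem:natural}
Let $(X,Z)$ be linear. Let $X'$ be an open convex semialgebraic subset of the intersection of $X$ with a complex affine subspace, and assume that \emph{(iii)} holds on $X'$. Then there is a map from the spectral sequence of $X'$ to that of $X$. On the first page, and on the groups $H_i(U)$, it is induced by the inclusions. These maps are compatible with composition.
\end{lem}
\begin{proof}
For an open inclusion we use extension by zero. So assume that $\iota:X'\to X$ is the inclusion of a whole affine slice, of complex codimension $e$. For a complex of sheaves $\mathcal F$ on $X$, the natural morphism $\iota^*\mathcal F[-2e]=\iota^*\mathcal F\otimes\iota^!\Z\to\iota^!\mathcal F$ gives a map
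$$
H^q_c(X';\iota^*\mathcal F)\to H_c^{q+2e}(X;\mathcal F).
$$
This is multiplication by the Thom class of $X'$.

Apply it to the direct images with proper support of the constant sheaves on $R_K$, on $U$ and on the pieces of the filtration. By base change the groups on the left are the corresponding groups for $X'$. Naturality in $\mathcal F$ gives a map of spectral sequences. By (iii) for $X'$, the manifolds $R_k\setminus R_{k-1}$ map to $X$ transversally to $X'$, and so does $U$. On these manifolds our map is therefore the Gysin map, which is Poincar\'e dual to the inclusion.
\end{proof}

\section{Finite determinacy}\label{sec:det}

Fix $d$, $r$ and $N\geq\max(2,r)$. Put $K=\lfloor(N-r)/2\rfloor$ and take $D\geq N+2$.

Consider tuples $t=(P,z,w)\in\Conf_k(\C^m)\times(\C^m)^r\times\C^r$ with $k\leq K$, where $w=0$ if $d=0$. Let $V_t$ be the set of $p\in V_P$ such that, for all $a$, we have $p(z_a)=w_a^d$ if $d\geq2$ and $p(z_a)=0$ if $d=0$. For $0\leq l\leq r$ let $T=T_{k,l}$ be the set of tuples for which $V_t\neq\emptyset$ and $\{z_1,\dots,z_r\}\setminus P$ has exactly $l$ elements.

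By \eqref{eq:interp}, the condition $V_t\neq\emptyset$ says only that the prescribed values are consistent when points coincide. So $T$ is a locally compact semialgebraic set. On $T$, the affine subspace $V_t$ has constant codimension $k(m+1)+l$ and depends continuously on $t$. Let $\mathrm{Aff}$ be the manifold of affine subspaces of $\Pol$ of this codimension. We identify $T$ with the graph of $t\mapsto V_t$, and let $\overline T$ be its closure in
$$
\operatorname{Sym}^k(\C^m)\times(\C^m)^r\times\C^r\times\mathrm{Aff}.
$$
Since $T$ is locally compact, it is open in $\overline T$. For a point $(P,z,w,V)$ of $\overline T$, let $\rho_1$ be the largest norm of a point of $P$ or of a point $z_a$, and zero if there are no such points. For $f\in\Pol$ let $\rho_f=\dist(f,V)$. The map $(\rho_1,\rho_f)$ is proper, because bounds on $\rho_1$ and $\rho_f$ confine $V$ to a compact set and also bound $w$. Let $F(f)\subset\overline T$ be its zero set.

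\begin{lem}\label{lem:jet}
At a point of $\overline T$ with $\rho_1=0$, the affine space $V$ is invariant under translation by $\mm^{2k+l}\cap\Pol$. In particular $F(f)=F(f')$ whenever $f,f'\in\Pol$ and $f-f'\in\mm^{2k+l}$.
\end{lem}
\begin{proof}
The space $\mm^{2k+l}\cap\Pol$ is spanned by monomials. Write such a monomial as a product of at least $2k+l$ coordinate functions. Given $t\in T$, assign two of the factors to each point of $P$ and one factor to each of the $l$ other points. Subtract from each assigned factor its value at the corresponding point. The new product lies in $\Pol$. It vanishes to second order on $P$ and vanishes at every $z_a$, so it is parallel to $V_t$. As the points tend to the origin, it tends to the original monomial.
\end{proof}

\begin{prop}\label{prop:adj}
Let $f\in\Pol$ be a singularity with $\mu(f)\leq D$, and let $0<\delta\ll\epsilon\ll1$. Let $f'\in M(f,\delta)$ satisfy $f-f'\in\mm^N$ and $\mu(f')\leq D$, and assume that the origin is the only singular zero of $f'$ in $\overline B_\epsilon$. Define $E^{d,r}(f')$ using radii $0<\delta'\ll\epsilon'\ll1$. Then the inclusion
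$$
E^{d,r}(f')\hookrightarrow E^{d,r}(f)
$$
induces an isomorphism on $H_i$ for $i\leq K$.
\end{prop}
\begin{proof}
Let $X$ be the space of polynomials $p\in M(f,\delta)$ together with $r$ points of $\Sigma^d_p$. Let $Z$ be given by the singular zeros of $p$ in $B_\epsilon$. There are none on $\partial B_\epsilon$, so $Z$ is proper over $X$. The open set $U$ is $E^{d,r}(f)$, a complex manifold of dimension $n=\dim\Pol+r\nu$.

By \eqref{eq:interp}, the pairs $(p,P)$ with $|P|=K+1$ and $p\in V_P$ form a manifold of complex dimension $\dim\Pol-K-1$. The fibres of $X\to M(f,\delta)$ have complex dimension at most $r\nu$. Hence $\dim_\R Z_{K+1}\leq2n-2K-2$, and Proposition \ref{prop:res} gives
$$
H_i(E^{d,r}(f))=H_c^{2n-i}(U)\simeq H^{2n-i}_c(R_K)\qquad\mbox{for } i\leq K.
$$

Define $X'$ and $Z'$ in the same way from $f'$, $\epsilon'$, $\delta'$. Then $X'$ is open in $X$. By the assumption on $f'$, all singular zeros in $B_\epsilon$ of a polynomial in $M(f',\delta')$ lie in $B_{\epsilon'}$. So $Z'$ is the restriction of $Z$ to $X'$, and $R'_K$ is open in $R_K$. By \eqref{eq:ss} it suffices to prove that extension by zero
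$$
H^*_c(Z'_k;\pm\Z)\to H^*_c(Z_k;\pm\Z)
$$
is an isomorphism for $k\leq K$.

Filter $Z_k$ by the closed sets on which $\{z_1,\dots,z_r\}\setminus P$ has at most $l$ elements, and do the same for $Z'_k$. By the five lemma we can treat each value of $l$ separately. Forgetting $p$ maps the $l$-th piece of $Z_k$ onto
$$
W=T_{k,l}\cap\{\rho_1<\epsilon,\ \rho_f<\delta\}.
$$
The fibre over $t$ is $M(f,\delta)\cap V_t$, so this map is an oriented bundle of open balls. Likewise the $l$-th piece of $Z'_k$ is a bundle of open balls, of the same dimension, over
$$
W'=T_{k,l}\cap\{\rho_1<\epsilon',\ \rho_{f'}<\delta'\}\subset W.
$$
Integration along the fibres commutes with extension by zero. We are thus reduced to the map $H^*_c(W';\pm\Z)\to H^*_c(W;\pm\Z)$.

Since $2k+l\leq N$, Lemma \ref{lem:jet} gives $F(f)=F(f')=:F$. Consider
$$
H^*_F(\overline T;(\pm\Z)_!)\to H^*_c(W';\pm\Z)\to H^*_c(W;\pm\Z).
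$$
The first map is an isomorphism by Lemma \ref{lem:box} applied to $(\rho_1,\rho_{f'})$. The composite is an isomorphism by the same lemma applied to $(\rho_1,\rho_f)$. Hence the second map is an isomorphism. The conditions imposed on $\epsilon$ and $\delta$ do not involve $f'$.
\end{proof}

\begin{thm}\label{thm:det}
Let $f$, $f'$ be singularities with $f-f'\in\mm^N$. For $2i+r\leq N$ the $\perm_r$-modules $H_i(E^{d,r}(f))$ and $H_i(E^{d,r}(f'))$ are isomorphic. In particular $H_i(U(f))\simeq H_i(U(f'))$ for $2i\leq N$.
\end{thm}
\begin{proof}
We may assume that $N\geq2$, that $f,f'\in\Pol$, and that $D$ is at least $N+2$, $\mu(f)$ and $\mu(f')$. Let $\mathbb A=f+(\mm^N\cap\Pol)$.

The space $\mm^N\cap\Pol$ contains the $N$-th power of each coordinate, multiplied by any affine function. It therefore realizes every $1$-jet at every point $z\neq0$. So the pairs $(p,z)$ with $p\in\mathbb A$ and $z\neq0$ a singular zero of $p$ form a variety of dimension $\dim\mathbb A-1$. Moreover the condition $\mu\leq D$ is Zariski open and holds at $f$. Hence there is a non-empty Zariski open set $\mathbb A^\circ\subset\mathbb A$ whose elements have $\mu\leq D$ and no singular zero except the origin.

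By Proposition \ref{prop:adj}, the isomorphism class of $H_i(E^{d,r}(p))$ is locally constant on $\mathbb A^\circ$. Since $\mathbb A^\circ$ is connected, it is constant. Since $\mathbb A^\circ$ is dense, the same proposition shows that this class is also that of $H_i(E^{d,r}(f))$ and that of $H_i(E^{d,r}(f'))$.
\end{proof}

\begin{rem}\label{rem:sharp}
The range for $U(f)$ cannot be improved. For $i\geq2$ the germs $x^{2i-1}$ and $x^{2i}$ agree modulo $\mm^{2i-1}$. By Fuks's computation \cite{fuks}, the space $H_i(\Br_{2i};\F_2)$ has larger dimension than $H_i(\Br_{2i-1};\F_2)$. The integral groups agree in degree $i-1$, so they differ in degree $i$.
\end{rem}

\section{Clusters of singular points}\label{sec:clusters}

In this section and the next the variables are $(x,y)\in\C^s\times\C^m$, and $\Pol$ consists of polynomials in all of them. Let $\Lambda\subset\Pol$ be the subspace of polynomials in $y$ alone. Let $g\in\Lambda$ be a singularity in the variables $y$, and let $B\subset\C^m$ be an open ball whose closure contains no critical point of $g$ other than $0$.

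Let $P=((x_1,y_1),\dots,(x_k,y_k))$ be an ordered configuration in $\C^s\times B$, with $2k\leq D$. Here each $x_j$ is a point of $\C^s$. The \emph{cluster} of $P$ over $x\in\C^s$ is $P_x=\{y_j\mid x_j=x\}$. Let $\Lambda_{P_x}\subset\Lambda$ be the space of polynomials with a singular zero at each point of $P_x$. We set
$$
\alpha(P)=\dist(g,V_P),\qquad\beta(P)=\max_x\ \dist(g,\Lambda_{P_x}).
$$
So $\alpha$ is the cost of making $g$ singular on $P$ by a single polynomial in $(x,y)$, and $\beta$ is the cost of doing so one slice at a time. The function $\alpha$ is continuous. The function $\beta$ is upper semicontinuous, because the clusters of a nearby configuration refine those of $P$. Restricting a polynomial to the slices shows that $\beta\leq C\alpha$ when the $x_j$ stay in a bounded set.

\begin{lem}\label{lem:alpha}
\begin{enumerate}[label=(\alph*),wide=0pt]
\item[]
\item If all the $x_j$ are zero, then $\alpha(P)=\beta(P)$.
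\item Replace each $x_j$ by $tx_j+c$, with $t>0$ and $c\in\C^s$. Then $\beta$ is unchanged, and $\alpha$ changes by a factor which is bounded above and below when $(t,c)$ ranges over a compact set. If $c=0$ and $t\geq1$, then $\alpha$ does not increase.
\item Let $a=(a_1,\dots,a_k)\in(\C^s)^k$, and partition the indices into the blocks $S_b$ on which $a_j$ takes a given value. Let $P_b$ be the part of $P$ indexed by $S_b$. There is a constant $C$ such that, for $(x_1,\dots,x_k)$ near $a$,
$$
\max_b\alpha(P_b)\leq\alpha(P)\leq C\max_b\alpha(P_b),\qquad\beta(P)=\max_b\beta(P_b).
$$
\end{enumerate}
\end{lem}
\begin{proof}
(a) We have $\Lambda_{P_0}\subset V_P$. The orthogonal projection $p\mapsto p(0,y)$ fixes $g$ and maps $V_P$ into $\Lambda_{P_0}$.

(b) The substitution $p\mapsto p((x-c)/t,y)$ is a linear automorphism of $\Pol$. It fixes $g$ and carries $V_P$ onto the space attached to the new configuration. For $c=0$ and $t\geq1$ its norm is at most one.

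(c) Only the second inequality needs proof. Choose a linear form $\ell$ on $\C^s$ which separates the distinct values among the $a_j$. Put
$$
\psi_b(x)=\prod_{j\notin S_b}\ell(x-x_j)^2,\qquad
\chi_b(x)=1-\prod_{j\in S_b}\left(1-\frac{\psi_b(x)}{\psi_b(x_j)}\right)^2.
$$
Near $a$ these polynomials have bounded coefficients. The $1$-jet of $\chi_b$ at $x_j$ is that of the constant $1$ if $j\in S_b$, and is zero otherwise. Given $p_b\in V_{P_b}$, the polynomial $g+\sum_b\chi_b\cdot(p_b-g)$ therefore has a singular zero at every point of $P$.

For each coordinate $u$ on $\C^s$, reduce this polynomial modulo the monic polynomial $\prod_j(u-u(x_j))^2$. This changes neither $g$ nor the $1$-jets at the points of $P$, and it is a uniformly bounded linear operation. The result lies in $V_P$, at distance at most $C\max_b\|p_b-g\|$ from $g$.
\end{proof}

For a bounded set $O\subset(\C^s)^k$, let $A(O,\delta)$ be the set of configurations with $(x_1,\dots,x_k)\in O$ and $\alpha<\delta$. Define $A'(O,\delta)$ in the same way with $\beta$. Then $A(O,\delta)\subset A'(O,C\delta)$. Taking cohomology with coefficients in a field, we get a map
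$$
\Phi_O:\varinjlim_{\delta\to0}H^*(A'(O,\delta))\to\varinjlim_{\delta\to0}H^*(A(O,\delta)).
$$
Let $\Phi_a$ be the direct limit of the maps $\Phi_O$ over the neighbourhoods $O$ of a point $a$. We use only semialgebraic sets $O$. The limits do not change if $\alpha$ is replaced by a function which agrees with it up to a bounded factor.

\begin{prop}\label{prop:cluster}
The map $\Phi_a$ is an isomorphism for every $a\in(\C^s)^k$.
\end{prop}
\begin{proof}
We argue by induction on $k\geq1$.
\begin{enumerate}[label=\emph{Step \alph*)},wide,labelindent=0pt]
\item Suppose that the $a_j$ are not all equal. Take neighbourhoods of $a$ which are products over the blocks $S_b$. By Lemma \ref{lem:alpha}(c) and the K\"unneth formula, $\Phi_a$ is the tensor product of the corresponding maps for the blocks. These are isomorphisms by induction.

\item Suppose that the $a_j$ are all equal. By Lemma \ref{lem:alpha}(b) we may assume that $a=0$. By the same lemma, simultaneous translation of the $x_j$ splits off as a contractible factor in both limits. So we may work in the subspace $x_1=0$. Let $O$ be a closed ball about the origin of this subspace, and let $S$ be its boundary. For $k=1$, the ball $O$ is a point and $S$ is empty. It suffices to show that $\Phi_O$ is an isomorphism.

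\item We first show that $\Phi_S$ is an isomorphism. Take the derived direct images of the constant sheaves under $A'(S,\delta)\to S$ and $A(S,\delta)\to S$, and pass to the direct limit in $\delta$. This gives a morphism of complexes of sheaves on $S$. Since $S$ is compact, hypercohomology commutes with the limit, and the induced map is $\Phi_S$.

A point $a\in S$ has a basis of neighbourhoods in $(\C^s)^k$ of the form $\{tu+(c,\dots,c)\}$, with $u$ near $a$ in $S$, $t$ near $1$ and $c$ near $0$. By Lemma \ref{lem:alpha}(b), the map on the cohomology of the stalks at $a$ is therefore $\Phi_a$. The coordinates of $a$ are not all equal, so this is an isomorphism by Step a). Hence so is $\Phi_S$.

\item Radial expansion preserves $\beta$ and does not increase $\alpha$. So $A(O\setminus0,\delta)$ deformation retracts onto $A(S,\delta)$, and similarly for $A'$. Thus $\Phi_{O\setminus0}$ is an isomorphism.

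\item Over the interior of $O$, both $A(O,\delta)$ and $A'(O,\delta)$ are open subsets of the manifold of configurations with $x_1=0$. In this manifold the equations $x_2=\dots=x_k=0$ define a closed complex submanifold. By Lemma \ref{lem:alpha}(a), the two open sets have the same intersection with it. The Thom isomorphism is natural for open inclusions. Hence the map
$$
\varinjlim H^*(A'(O,\delta),A'(O\setminus0,\delta))\to\varinjlim H^*(A(O,\delta),A(O\setminus0,\delta))
$$
is an isomorphism. By Step d) and the five lemma, so is $\Phi_O$.\qedhere
\end{enumerate}
\end{proof}

Now let $h(x)\in\mm^N\cap\Pol$ be a singularity in the variables $x$. Put $f=g+h$, and assume $D\geq N+2$. Given $\delta>0$, choose a closed ball $\Delta\subset\C^s$ about $0$ on which $|h|<\delta$ and on which $h$ has no critical point other than $0$. Let $\Delta^\circ$ be its interior, and set
$$
W_k^\infty=\{P\in\Conf_k(\Delta^\circ\times B)\mid\beta(P)<\delta\}.
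$$
For small $\delta'$, the singular zeros in $\Delta\times\overline B$ of the elements of $M(f,\delta')$ are close to the origin. So we may use $\Delta^\circ\times B$ in place of the Milnor ball of $f$. We then have $W_k(f,\delta')\subset W_k^\infty$.

\begin{cor}\label{cor:cluster}
Let $2k\leq N$. If $\delta$ is small enough, and $\delta'$ is small enough in terms of $\delta$ and $\Delta$, then
$$
H_*(W_k(f,\delta');\pm\Z)\to H_*(W_k^\infty;\pm\Z)
$$
is an isomorphism.
\end{cor}
\begin{proof}
The case $k=0$ is trivial. For $k\geq1$ we show that the inclusion of the spaces of ordered configurations is a cohomology isomorphism over every field. It is then an integral homology isomorphism of free $\perm_k$-spaces, and the statement follows.

The ordered version of $W^\infty_k$ is $A'((\Delta^\circ)^k,\delta)$. Shrinking $\Delta$ gives a homotopy equivalence, by scaling in $x$. Shrinking $\delta$ also does, by Lemma \ref{lem:monotone}, with a threshold which by scaling is independent of $\Delta$. So the cohomology of this space is the source of $\Phi_0$.

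Consider the closure of the graph of $P\mapsto V_P$ in the product of $(\Delta\times\overline B)^k$ with the Grassmannian. On this compact set we have the two continuous functions
$$
\dist(f,V)\qquad\mbox{and}\qquad\max(|x_1|,\dots,|x_k|,\dist(g,V)).
$$
Every element of $V$ has a singular zero at each of the $k$ points. So at a zero of either function all the points are at the origin. There $h\in V$, by Lemma \ref{lem:jet} with $r=0$. Hence the two functions have the same zero set, and their sublevel sets are mutually cofinal. Together with Lemma \ref{lem:monotone}, this identifies the cohomology of the ordered version of $W_k(f,\delta')$ with the target of $\Phi_0$. All the maps involved are restrictions, so Proposition \ref{prop:cluster} applies.
\end{proof}

\section{Natural maps to loop spaces}\label{sec:loop}

We keep the notation of Section \ref{sec:clusters}, and assume also that $D\geq\mu(f)$.

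\begin{df}
For small $\delta$, let $Y_s(g)$ be the set of $(p,q_1,\dots,q_s)\in\Lambda^{s+1}$ such that $\|p-g\|<\delta$ and no singular zero of $p$ in $B$ is a common zero of $q_1,\dots,q_s$.
\end{df}

\begin{rem}\label{rem:Y}
This is the space defined in the introduction, for the unfolding $\Lambda$. Its homotopy type does not depend on the unfolding. Indeed, the defining condition is invariant under scaling the tangent vectors, so $Y_s(g)$ has the homotopy type of the local complement of an analytic germ at $(g;0,\dots,0)$. Suppose that $G'(y,\lambda)=G(\psi(y,\lambda),\varphi(\lambda))$ is induced from the miniversal unfolding $G$ by a submersion $\varphi$. At a critical point we have $\partial_\xi G'=\partial_{\varphi_*\xi}G$. So the analytic germ for $G'$ is the preimage of that for $G$ under the submersion induced by $\varphi$ on $s$-tuples of tangent vectors.
\end{rem}

For $p\in\Pol$ we define the \emph{partial jet}
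$$
jp:\Delta\to\Lambda^{s+1},\qquad jp(x)=\bigl(p(x,\cdot),\ \partial_1p(x,\cdot),\dots,\partial_sp(x,\cdot)\bigr),
$$
where the derivatives are taken in the directions of $\C^s$. The map $j$ is linear and injective. Since $dh\neq0$ on $\partial\Delta$, we have $jf(\partial\Delta)\subset Y_s(g)$. Choose $\kappa>0$ such that the $\kappa$-neighbourhood of $jf(\partial\Delta)$ lies in the open set $Y_s(g)$.

Let $\cC$ be the set of continuous maps $\sigma=(\sigma_0,\dots,\sigma_s):\Delta\to\Lambda^{s+1}$ with $\|\sigma_0-g\|<\delta$ on $\Delta$ and $\|\sigma-jf\|<\kappa$ on $\partial\Delta$. It is open and convex. Let $\cU\subset\cC$ be the open subset of maps with values in $Y_s(g)$. For small $\delta'$ we have $j(M(f,\delta'))\subset\cC$, and a polynomial $p\in M(f,\delta')$ lies in $U(f)$ exactly when $jp\in\cU$.

Restriction to $\partial\Delta$ is a fibration of $\cU$ over a convex set. The space $\cU$ is non-empty, since it contains $j(U(f))$, and $Y_s(g)$ is connected. So the fibre, and hence $\cU$, has the homotopy type of $\Omega^{2s}Y_s(g)$.

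\begin{thm}\label{thm:loop}
Let $f=g(y)+h(x)$, where $g$ and $h$ are singularities and $h\in\mm^N$. The map
$$
j:U(f)\to\cU\simeq\Omega^{2s}Y_s(g)
$$
induces an isomorphism on $H_i$ for $2i\leq N$.
\end{thm}
\begin{proof}
Put $K=\lfloor N/2\rfloor$. For $e\geq sD$, let $\cC_e\subset\cC$ consist of the maps which are polynomial of degree at most $e$ in $(x,\bar x)$. Let $\cU_e=\cU\cap\cC_e$. The homology of an open subset of a normed space is computed by affine chains, and the vertices of such a chain can be moved into any dense subspace. By the Stone--Weierstrass theorem we get $H_*(\cU)=\varinjlim_eH_*(\cU_e)$.

For $\sigma\in\cC_e$, let $Z(\sigma)$ be the set of $(x,y)\in\Delta\times\overline B$ such that
$$
\sigma_0(x)(y)=0,\qquad d_y\sigma_0(x)(y)=0,\qquad\sigma_1(x)(y)=\dots=\sigma_s(x)(y)=0.
$$
By the choice of $\delta$ and $\kappa$, there are no solutions on the boundary of $\Delta\times\overline B$. So $Z$ lies in $\cC_e\times\Delta^\circ\times B$ and is proper over $\cC_e$. The set on which $Z(\sigma)$ is empty is $\cU_e$.

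These are $m+s+1$ complex linear equations in $\sigma$. For $\sigma=jp$ they say that $(x,y)$ is a singular zero of $p$. By \eqref{eq:interp}, the equations at $K+1$ distinct points are independent already on $j(\Pol)$. Hence all the terms of
$$
j(M(f,\delta'))\subset\cC_e\subset\cC_{e+1}\subset\cdots
$$
are linear of codimension one, and Lemma \ref{lem:natural} applies to each inclusion.

Let $W_k(\cC_e)$ be the configuration spaces of Corollary \ref{cor:ss}. They form an increasing sequence of open subsets of $W_k^\infty$. We claim that their union is all of $W^\infty_k$. Let $P\in W_k^\infty$. For each of the finitely many $x$ with $P_x\neq\emptyset$, choose $p_x\in\Lambda_{P_x}$ with $\|p_x-g\|<\delta$. A partition of unity gives $\sigma\in\cC$ which equals $jf$ on $\partial\Delta$ and takes the value $(p_x,0,\dots,0)$ at each such $x$. Approximate $\sigma$ uniformly by a polynomial map, and correct its values at these points by interpolation. This gives an element of some $\cC_e$ whose set $Z$ contains $P$, as claimed.

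Now take the direct limit over $e$ of the spectral sequences of Corollary \ref{cor:ss}. The spectral sequence of $M(f,\delta')$ maps to this limit. On the first page the map is
$$
H_*(W_k(f,\delta');\pm\Z)\to H_*(W^\infty_k;\pm\Z),\qquad 0\leq k\leq K,
$$
which is an isomorphism by Corollary \ref{cor:cluster}. The filtrations are finite, so the abutments are isomorphic. In degree $i\leq K$ the map of abutments is $j_*:H_i(U(f))\to H_i(\cU)$.
\end{proof}

\section{Stabilization and computations}\label{sec:comp}

\subsection{Stabilization results}

\begin{thm}\label{thm:twisted}
Let $f$, $f'$ be singularities with $f-f'\in\mm^N$, and let $2i+(2\nu+1)r\leq N$. Then
$$
H_i(U(f);\cH_d(f)^{\otimes r})\simeq H_i(U(f');\cH_d(f')^{\otimes r}).
$$
For every Schur functor $\mathbb S$ of degree $r$, the groups $H_i(U(f);\mathbb S(\cH_d(f)\otimes\Q))$ and $H_i(U(f');\mathbb S(\cH_d(f')\otimes\Q))$ are isomorphic.
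\end{thm}
\begin{proof}
We use induction on $r$. Put $j=i+\nu r$, so that $2j+r\leq N$. By Theorem \ref{thm:det}, the left hand side of \eqref{eq:split} is the same for $f$ and $f'$. The summands with $|S|<r$ are the same by induction, because
$$2(j-\nu|S|)+(2\nu+1)|S|=2j+|S|\leq N.$$
All these groups are finitely generated, so we can cancel those summands.

Over $\Q$ the same induction works in the representation ring of $\perm_r$. Taking isotypic components gives the second statement.
\end{proof}

\begin{cor}
Let $f_\infty\in\mm^2$ be any germ, and let $f_n$ be singularities with $f_n-f_\infty\in\mm^n$. Up to isomorphism, $H_i(U(f_n))$ is independent of $n$ for $n\geq2i$. The same holds for $H_i(E^{d,r}(f_n))$ when $n\geq2i+r$, and for $H_i(U(f_n);\cH_d(f_n)^{\otimes r})$ when $n\geq2i+(2\nu+1)r$. \qed
\end{cor}

\subsection{Superelliptic singularities}
For $g=y^d$ we use the versal unfolding by monic polynomials of degree $d$. By Remark \ref{rem:Y} and weighted homogeneity,
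$$
Y_s(y^d)\simeq\left\{(p,q_1,\dots,q_s)\ \middle|\ \begin{array}{l}p\mbox{ is monic of degree } d,\ \deg q_a<d,\\ p,\,p',\,q_1,\dots,q_s\mbox{ have no common root}\end{array}\right\}.
$$

\begin{thm}\label{thm:super}
Let $d\geq2$. There is a map $S^{2s+1}\to Y_s(y^d)$ which is an $\ell$-local equivalence for every prime $\ell>d/2$, and a homotopy equivalence for $d=2,3$. Consequently, for $2i\leq n$ and $\ell>d/2$,
$$
H_i(U(y^d+x^n);\Z_{(\ell)})\simeq H_i(\Br_n;\Z_{(\ell)}),\qquad H_i(U(y^3+x^n))\simeq H_i(\Br_n).
$$
\end{thm}
\begin{proof}
Let $X$ be the affine space of all tuples $(p,q_1,\dots,q_s)$, and let $Z$ be given by the common roots of $p,p',q_1,\dots,q_s$. Put $K=\lfloor d/2\rfloor$. Then $Z_{K+1}$ is empty, $(X,Z)$ is linear of codimension $s+1$, and $W_k=\Conf_k(\C)$ for $k\leq K$. Corollary \ref{cor:ss} gives a spectral sequence converging to $H_i(Y_s(y^d))$, with first page
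$$
H_{i-(2s+1)k}(\Br_k;\pm\Z),\qquad0\leq k\leq\lfloor d/2\rfloor.
$$
The terms with $k=0,1$ are copies of $\Z$ in degrees $0$ and $2s+1$. The other terms lie in degrees at least $4s+2$, and they are absent for $d\leq3$. The space $Y_s(y^d)$ is the complement of a subvariety of complex codimension $s+1$, so it is $2s$-connected. Choose a map $S^{2s+1}\to Y_s(y^d)$ which generates $H_{2s+1}$.

Let $2\leq k<\ell$. Then $k!$ is invertible in $\Z_{(\ell)}$, so $H_*(\Br_k;\pm\Z_{(\ell)})$ is the sign summand of the $\Z_{(\ell)}$-homology of the pure braid group. That homology is torsion free, and rationally it does not contain the sign representation (\cite{coh}, \cite{ls}). So the summand vanishes. This proves the first statement.

The second statement follows from Theorem \ref{thm:loop}, applied to $y^d+x^n$ and to $y^2+x^n$, since $U(y^2+x^n)\simeq\Conf_n(\C)$.
\end{proof}

\subsection{The second homology group}
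Let $f$ be a singularity on $\C^m$, with Hessian $Q$ and cubic part $f_3$. Put
$$
C(f)=\{[v]\in\mathbb P(\ker Q)\mid f_3(v)=0\},
$$
and let $c(f)$ be the number of its connected components.

\begin{lem}\label{lem:W2}
For small $\delta$, the space $W_1(f,\delta)$ is acyclic. Moreover
$$H_0(W_2(f,\delta);\pm\Z)\simeq(\Z/2)^{c(f)},\qquad H_*(W_2(f,\delta);\pm\Q)=0.$$
\end{lem}
\begin{proof}
The sets $W_1(f,\delta)$ form a basis of neighbourhoods of $0\in\C^m$. So the first statement follows from Lemma \ref{lem:monotone}.

The space $\Conf_2(\C^m)$ is the complement of a smooth divisor in the smooth variety of subschemes $\xi\subset\C^m$ of length two. A meridian of this divisor exchanges the two points. Each $\xi$ is a local complete intersection, so the squares $I_\xi^2$ of the ideals form a flat family. Thus $\xi\mapsto\dist(f,I_\xi^2\cap\Pol)$ is a continuous extension of $P\mapsto\dist(f,V_P)$.

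Among subschemes of $\overline B_\epsilon$, this function can vanish only when $\xi$ is supported at the origin. Choose linear coordinates with $I_\xi=(z_1^2,z_2,\dots,z_m)$. Then $f\in I_\xi^2$ exactly when the coefficients of $z_1^2$, of $z_1z_j$ for $j\geq2$, and of $z_1^3$ vanish. So the zero set is $C(f)$, and it lies in the divisor.

The sublevel sets $\mathcal N(\delta)$ form a basis of neighbourhoods of $C(f)$, and $W_2(f,\delta)$ is the complement of the divisor in $\mathcal N(\delta)$. By Lemma \ref{lem:monotone}, for small $\delta$ the components of $\mathcal N(\delta)$ correspond to those of $C(f)$. Each of them stays connected when the divisor is removed, and contains a meridian. So each contributes $\Z/2$ to $H_0$.

Finally, the derived direct image of $\pm\Q$ has zero stalks along the divisor. Hence $\varinjlim_\delta H^*(W_2(f,\delta);\pm\Q)=0$, and Lemma \ref{lem:monotone} gives the last statement.
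\end{proof}

\begin{thm}\label{thm:H2}
For every singularity $f$ we have $H_2(U(f))\simeq(\Z/2)^{c(f)}$. The number $c(f)$ is $0$ for $A_1$ and $A_2$, is $3$ for $D_4$, is $2$ for $D_n$ with $n\geq5$, and is $1$ in all other cases.
\end{thm}
\begin{proof}
Apply Corollary \ref{cor:ss} with $K=2$. By Lemma \ref{lem:W2}, the terms with $k=0,1$ lie in degrees $0$ and $1$. They support no non-zero differentials, so $H_2(U(f))=H_0(W_2(f,\delta);\pm\Z)$.

In corank at most one, $C(f)$ is empty for $A_1$ and $A_2$, and is a point otherwise. In corank two, the binary cubic $f_3|_{\ker Q}$ has three distinct roots exactly for $D_4$, and two distinct roots exactly for $D_n$ with $n\geq5$ (see \cite{agv}). Otherwise $C(f)$ is a point or a projective line. In corank at least three, $C(f)$ is a projective space or a projective hypersurface of positive dimension, and so is connected.
\end{proof}

\subsection{Stable Betti numbers}
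By Theorem \ref{thm:super}, every series $y^d+x^n$ has the stable rational homology of a circle. In three variables the answer can be much larger.

\begin{thm}\label{thm:exp}
For $2i\leq n$ we have
$$
H_i(U(y_1^3+y_2^3+x^n);\Q)\simeq H_i(\Omega^2(S^3\vee S^9\vee S^{10});\Q).
$$
In particular, the sum of the stable Betti numbers in degrees at most $i$ grows exponentially with $i$.
\end{thm}
\begin{proof}
The singularity $g=y_1^3+y_2^3$ is of type $D_4$. Its delta invariant is $3$, so a nearby curve has at most three singular points. Hence Corollary \ref{cor:ss}, with $K=3$, computes $H_*(U(g))$ in all degrees. The rational Poincar\'e polynomial of $U(g)$ is $1+t+t^3+t^4$ (\cite{bri}). By Lemma \ref{lem:W2}, the terms with $k\leq2$ contribute $1+t$ and support no rational differentials. So $H_j(W_3(g,\delta);\pm\Q)$ is $\Q$ for $j=0,1$, and is zero otherwise.

Now apply Corollary \ref{cor:ss} to the space of all pairs $(p,q)\in\Lambda^2$ with $\|p-g\|<\delta$. Here $Z$ is given by the singular zeros of $p$ at which $q$ vanishes. This pair is linear of codimension $2$, with the same spaces $W_k(g,\delta)$, and $U=Y_1(g)$. It follows that $Y_1(g)$ has rational Poincar\'e polynomial $1+t^3+t^9+t^{10}$.

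The space $Y_1(g)$ is simply connected, so rationally it is a complex $S^3\cup e^9\cup e^{10}$ with zero cellular differential. We have $\pi_8(S^3)\otimes\Q=0$, and $\pi_9(S^3\vee S^9)\otimes\Q$ is detected by homology. Hence both attaching maps are rationally trivial, and Theorem \ref{thm:loop} gives the isomorphism.

The rational homotopy Lie algebra of $S^3\vee S^9\vee S^{10}$ is free on three generators. The rational homology of its double loop space is the free graded commutative algebra on the shifted homotopy groups (see \cite{fht}). This gives the growth statement.
\end{proof}

\end{document}
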